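\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{ex}{Example}[section]

\title{Symmetry Adapted Certificates for Hilbert's 17th Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine, for every finite group $G\subset O(n)$ and up to a factor polynomial in $n$, how many squares are needed in a symmetry adapted solution of Hilbert's 17th problem. The answer is the least dimension of a representation of $G$ that contains every character of every elementary abelian $2$-subgroup. We also prove that Pfister's bound $2^n$ holds equivariantly for all finite groups, and that it is attained for sign changes. For symmetric polynomials the number of squares is $(4/3^{3/4})^{n+o(n)}$. This rate is attained by a classical subdiscriminant, which needs fewer than $2n$ squares when symmetry is ignored.
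\end{abstract}

\section{Introduction}

Our subject is the number of squares in certificates of nonnegativity that respect a symmetry. Let $n\ge 2$, let $G\subset O(n)$ be a finite group, and let $f\in\R[x_1,\dots,x_n]$ be $G$-invariant of degree $2d$. Let $m(x)$ be the vector of monomials of degree at most $d$, and write $m(gx)=D(g)m(x)$. The \emph{symmetry adapted Gram spectrahedron} of $f$ is
\[
K_f^G=\big\{Q\succeq 0 \ \big|\ f=m(x)^TQm(x),\ \ D(g)^TQD(g)=Q \text{ for all } g\in G\big\}.
\]
A matrix of rank $r$ in this set writes $f$ as a sum of squares of $r$ polynomials which $G$ transforms orthogonally among themselves. The set can be empty for nonnegative $f$. By Artin's solution of Hilbert's 17th problem and averaging, however, $K^G_{h^2f}$ is nonempty for some invariant polynomial $h\neq0$. We call its elements \emph{certificates} for $f$, and we put
\[
\ell_G(f)=\min\big\{\rank Q \ \big|\ Q\in K^G_{h^2f},\ 0\ne h\in\R[x]^G\big\},
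\qquad p(G)=\sup_{f}\ \ell_G(f).
\]
The supremum is over nonnegative invariants of all degrees. We call $p(G)$ the \emph{equivariant Pythagoras number}.

For the trivial group, Pfister \cite{Pfister} proved $p(G)\le 2^n$, and $p(G)\geq n+2$ follows from \cite{CEP}. Lengths without denominators are studied in \cite{CLR,Scheiderer}. Symmetry adapted Gram matrices go back to Gatermann and Parrilo \cite{GP}. Heaton, Ho\c sten and Shankar \cite{HHS} asked for their lowest ranks and treated symmetric quadratic forms, ternary quartics and ternary sextics, without denominators. The existence of invariant certificates is studied in \cite{CKS,PS}, and Hassett and Tschinkel \cite{HT} develop equivariant Pfister forms for use in birational geometry. The closest relative of our main result is a theorem of Br\"ocker \cite{Broecker}; see also \cite{MRS}. It says that the largest rank of an elementary abelian $2$-subgroup of $G$ is the number of inequalities needed to describe $\R^n/G$ generically. We show that the characters of these subgroups control the number of squares.

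Section \ref{sec:prelim} translates certificates into rational covariants and lists the classical results we use. In Section \ref{sec:exterior} we prove that every nonnegative invariant is the squared norm of a covariant with values in the exterior algebra. Hence $p(G)\le2^n$ for every $G$. Section \ref{sec:main} contains the main theorem. Let $w(G)$ be the least dimension of a real representation whose restriction to each elementary abelian $2$-subgroup contains all characters of that subgroup. Then
\[
w(G)\ \le\ p(G)\ \le\ 4n^4\,w(G).
\]
Together with Section \ref{sec:exterior}, this gives $p(G)=2^n$ whenever $G$ contains all sign changes. The upper bound needs a polynomial estimate for ordinary Pythagoras numbers of real function fields. We know of no such estimate in the literature, so we prove one, without trying to optimize it. In Section \ref{sec:symmetric} we apply the theory to symmetric polynomials and obtain, for large $n$,
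\[
\frac1e\binom{n}{\lfloor n/4\rfloor}\ \le\ p(S_n)\ \le\ 8n^4\binom{n}{\lfloor n/4\rfloor}.
\]
Thus $p(S_n)^{1/n}$ tends to $4/3^{3/4}\approx1.7548$. We do not determine the best polynomial factors, and we give no bound on the degree of $h$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Covariants and Gram matrices}

Put $V=\R^n$, $L=\R(x_1,\dots,x_n)$ and $F=L^G$. All representations are real and carry an invariant inner product. We extend inner products \emph{bilinearly} to larger fields and write $\|\Phi\|^2=\langle\Phi,\Phi\rangle$. The \emph{covariants} with values in a representation $W$ are the elements of
\[
M_W=(L\otimes W)^G,
\]
that is, the rational maps $\Phi$ with $\Phi(gx)=g\Phi(x)$. By Galois descent, $M_W$ has dimension $\dim W$ over $F$. The quadratic form $\Phi\mapsto\|\Phi\|^2$ takes values in $F$. It is anisotropic because $L$ is a real field.

\begin{lemma}\label{lem:dictionary}
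Let $f$ be an invariant polynomial.
\begin{enumerate}
\item[a)] If $Q$ is an $N\times N$ certificate for $f$, then $f=\|\Phi\|^2$ for a covariant with values in $\R^N/\ker Q$.
\item[b)] If $f=\|\Phi\|^2$ with $\Phi\in M_W$, then $f$ has a certificate $Q\in K^G_{h^2f}$ such that the representation $\R^N/\ker Q$ embeds in $W$. If $f$ is a form, then $h$ and the squares can be taken homogeneous.
\end{enumerate}
\end{lemma}
\begin{proof}
For a), give $\R^N/\ker Q$ the inner product $Q$ and take the class of $m(x)/h$. For b), let $h$ be the product of the $G$-translates of a common denominator of $\Phi$. Then $\Psi=h\Phi$ is a polynomial covariant with $\|\Psi\|^2=h^2f$. If $f$ is a form, replace $h$ and $\Psi$ by their parts of highest degree. Write $\Psi=Am(x)$. The matrix $A$ is equivariant, and $Q=A^TA$ is the desired certificate.
\end{proof}

So $\ell_G(f)$ is the least $\dim W$ such that $f=\|\Phi\|^2$ for some $\Phi\in M_W$. For $G=S_n$, a certificate has one block $Q_\lambda$ for each irreducible representation $[\lambda]$, repeated $\dim[\lambda]$ times \cite{GP,HHS}. The rank of $Q_\lambda$ is the multiplicity of $[\lambda]$ in $\R^N/\ker Q$.

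We fix an orthogonal basis $\theta_1,\dots,\theta_n$ of $M_V$. For $S\subset\{1,\dots,n\}$ we set
\[
a_i=\|\theta_i\|^2,\qquad \theta_S=\bigwedge_{i\in S}\theta_i,\qquad a_S=\|\theta_S\|^2=\prod_{i\in S}a_i .
\]
The $\theta_S$ are pairwise orthogonal covariants with values in the exterior algebra $\Lambda V$.

\subsection{Orderings and valuations}

Let $F_0\supset\R$ be a real field. Its orderings form a compact space in which the sets $\{P\mid a>_P0\}$ are open. An element that is positive at every ordering is a sum of squares \cite[Chapter VIII]{Lam}. For an ordering $P$, the elements bounded by a real number form a valuation ring $\OO_P$ with residue field $\R$. We write $\st_P:\OO_P\to\R$ for the residue map. Whenever we write $\st_P(a)$, we also assert that $a\in\OO_P$. If $a$ is bounded at all orderings, then $\st_P(a)$ is continuous in $P$.

We use the following approximation theorem \cite[Section 3.2]{EP}. Let $\OO_1,\dots,\OO_r$ be the valuation rings lying over $\OO_P$ in a finite extension of $F_0$, with residue fields $\kappa_1,\dots,\kappa_r$. Then
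\begin{equation}\label{eq:crt}
\OO_1\cap\dots\cap\OO_r\longrightarrow\kappa_1\times\dots\times\kappa_r\quad\text{is surjective.}
\end{equation}

\subsection{Pfister forms}

An $r$-fold Pfister form is a quadratic form $\langle1,b_1\rangle\otimes\dots\otimes\langle1,b_r\rangle$.

\begin{theorem}\label{thm:classical}
Let $\varphi$ be an $r$-fold Pfister form over a field $F_0\supset\R$.
\begin{enumerate}
\item[a)] The nonzero values of $\varphi$ form a group. An element $b\neq0$ lies in this group if and only if $\varphi\otimes\langle1,-b\rangle$ is hyperbolic.
\item[b)] If $\varphi$ is isotropic over a finite extension $F_1/F_0$, then every norm from $F_1$ is a value of $\varphi$.
\item[c)] If $r>\operatorname{trdeg}(F_0/\R)$ and $\varphi$ is indefinite at every ordering, then $\varphi$ is hyperbolic.
\end{enumerate}
\end{theorem}

Part a) is due to Pfister \cite[Chapter X]{Lam}. Part b) is Scharlau's norm principle \cite[Chapter VII]{Lam}, since isotropic Pfister forms are hyperbolic. Part c) combines Pfister's local-global principle with the Elman--Lam theorem that $I^rF_0$ is torsion free in this range \cite{EL}, \cite[Section 35]{EKM}.

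\section{The Exterior Algebra}\label{sec:exterior}

In this section we find one representation that works for all nonnegative invariants. The first step is a generic version of the Procesi--Schwarz theorem \cite{PS}.

\begin{prop}\label{prop:PS}
An ordering of $F$ at which $a_1,\dots,a_n$ are positive extends to $L$.
\end{prop}
\begin{proof}
Let $R$ be the real closure, and embed $L$ in $R(\sqrt{-1})$ over $F$. Since $L/F$ is Galois, conjugation restricts to an element $g\in G$ with $g^2=1$. Let $V^\pm$ be the eigenspaces of $g$ on $V$. Equivariance gives $\overline{\theta_i}=g\theta_i$, so the $\theta_i$ lie in the $n$-dimensional $R$-vector space
\[
(R\otimes V^+)\oplus\sqrt{-1}\,(R\otimes V^-).
\]
They form an orthogonal basis of it, so the inner product is positive definite on this space. It is negative definite on the second summand. Hence $V^-=0$, so $g=1$ and $L\subset R$.
\end{proof}

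\begin{theorem}\label{thm:exterior}
Every nonnegative $G$-invariant polynomial $f$ is the squared norm of a covariant with values in $\Lambda V$. In particular $p(G)\le2^n$. If $f$ is a form of degree $2d$, then $\bigoplus_{j\equiv d \bmod 2}\Lambda^jV$ suffices, and $\ell_G(f)\le2^{n-1}$.
\end{theorem}
\begin{proof}
Assume $f\neq0$, and let $\varphi=\bigotimes_{i=1}^n\langle1,a_i\rangle$. By Artin's theorem $f$ is positive at every ordering of $L$. By Proposition \ref{prop:PS}, the $(n+1)$-fold Pfister form $\varphi\otimes\langle1,-f\rangle$ is therefore indefinite at every ordering of $F$. Parts c) and a) of Theorem \ref{thm:classical} give elements $c_S\in F$ with
\begin{equation}\label{eq:pfister}
f=\sum_S c_S^2\,a_S=\Big\|\sum_Sc_S\theta_S\Big\|^2 .
\end{equation}
If $f$ is a form of degree $2d$, apply this to the group generated by $G$ and $-I$. As in Lemma \ref{lem:dictionary}, we get $h^2f=\|\Psi\|^2$ with $h$ and $\Psi$ homogeneous. Invariance under $-I$ makes $\deg h$ even, so $\Psi(-x)=(-1)^d\Psi(x)$. Since $-I$ acts on $\Lambda^jV$ by $(-1)^j$, only components with $j\equiv d$ occur in $\Psi$.
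\end{proof}

\begin{cor}\label{cor:hooks}
Every nonnegative symmetric form $f$ has a certificate in which $\rank Q_\lambda\le1$ for hooks $\lambda$ and $Q_\lambda=0$ otherwise. Moreover, there is a single rational function $\psi$ with
\[
f=\sum_{\sigma\in S_n}\psi(\sigma x)^2 .
\]
\end{cor}
\begin{proof}
Write $V=\R\oplus V_0$, so that $\Lambda^jV\cong\Lambda^jV_0\oplus\Lambda^{j-1}V_0$. The representation in Theorem \ref{thm:exterior} is then the sum of the hooks $\Lambda^0V_0,\dots,\Lambda^{n-1}V_0$, each taken once. It embeds isometrically in the regular representation. The coordinates of a covariant with values there are the translates of one function.
\end{proof}

For $n=3$ the blocks are the trivial, standard and alternating ones, and the total rank is at most four. This is the pattern found in \cite[Section 2]{HHS} for $x_1^6+x_2^6+x_3^6-3x_1^2x_2^2x_3^2$. With a denominator, it is available for all nonnegative symmetric ternary forms.

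\section{Equivariant Pythagoras Numbers}\label{sec:main}

In this section we compare $p(G)$ with an invariant of the abstract group $G$. The trivial subgroup counts as an elementary abelian $2$-subgroup.

\begin{definition}
A representation $W$ of $G$ is \emph{full} if, for every elementary abelian $2$-subgroup $E\subset G$, each character $E\to\{\pm1\}$ occurs in $W$. We write $w(G)$ for the least dimension of a full representation.
\end{definition}

\begin{theorem}\label{thm:main}
For every finite group $G\subset O(n)$ we have $w(G)\le p(G)\le 4n^4\,w(G)$. More precisely:
\begin{enumerate}
\item[a)] There is a nonnegative invariant polynomial $f$ such that $W$ is full whenever $f=\|\Phi\|^2$ with $\Phi\in M_W$.
\item[b)] If $W$ is full, then every nonnegative invariant polynomial is the squared norm of a covariant with values in the sum of $4n(n+1)$ copies of $W\otimes(\R\oplus\Lambda^2V)$.
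\end{enumerate}
\end{theorem}

The inequalities follow from a) and b), because $4n(n+1)\big(1+\binom n2\big)=2n(n^3+n+2)\le4n^4$. We prove a) first. For b) we show that the stated blocks suffice, and then we bound their ranks.

\subsection{Necessary Blocks}

Let $E\subset G$ be an elementary abelian $2$-subgroup. Choose linear coordinates $y_1,\dots,y_n$ in which $E$ is diagonal, and give them real weights that are linearly independent over $\Q$. The \emph{initial term} of a polynomial is its term of least weight. The initial term of a quotient is the quotient of the initial terms. Thus a nonzero $\Phi\in L\otimes W$ has an initial term $y^\alpha\xi$ with $\alpha\in\mathbb Z^n$ and $0\neq\xi\in W$. We call $\xi$ its initial vector.

If $f\ne0$ is a sum of squares in $L$, its initial term has the form $cy^{2\alpha}$. Let $\chi_f$ be the character by which $E$ acts on $y^\alpha$. Then $\chi_{ff'}=\chi_f\chi_{f'}$, and $\chi_{h^2}=1$ for $0\ne h\in F$.

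\begin{lemma}\label{lem:initial}
If $f=\|\Phi\|^2\neq0$ with $\Phi\in M_W$, then $E$ acts on the initial vector of $\Phi$ by $\chi_f$. In particular $\chi_f$ occurs in $W$.
\end{lemma}
\begin{proof}
If $\Phi$ has initial term $y^\alpha\xi$, then $f$ has initial term $\|\xi\|^2y^{2\alpha}$. Now take initial terms in $\Phi(gy)=g\Phi(y)$ for $g\in E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} a)]
The initial vectors of $\theta_1,\dots,\theta_n$ are pairwise orthogonal, so they form a basis of $V$. By Lemma \ref{lem:initial}, $E$ acts on them by $\chi_{a_1},\dots,\chi_{a_n}$. Since $E$ acts faithfully, these generate its character group. Hence every character of $E$ equals $\chi_{a_S}$ for some $S$.

List all pairs $(E_j,\chi_j)$ consisting of an elementary abelian $2$-subgroup and a character of it. For each $j$ choose coordinates as above and weights $\omega_{j1},\dots,\omega_{jn}$, with all the numbers $\omega_{ji}$ algebraically independent. Choose $S_j$ so that $a_{S_j}$ has character $\chi_j$ for the $j$th choice.

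The weight of the initial term is a real valued valuation $v_j$ of $L$, and $v_j(F^\times)$ has finite index in $v_j(L^\times)$. So the ratios of nonzero values of $v_j$ on $F$ generate the field $\Q(\omega_{j2}/\omega_{j1},\dots,\omega_{jn}/\omega_{j1})$. These fields are distinct, so the $v_j$ are pairwise inequivalent on $F$. By weak approximation there are $h_j\in F$ with $v_j(h_j)=0$ and with $v_l(h_j)$ as large as we like for $l\neq j$. We can therefore arrange that
\[
f=\sum_jh_j^2\,a_{S_j}
\]
has the same initial term as its $j$th summand for the $j$th choice of weights. Multiplying by the square of an invariant makes $f$ a polynomial and does not change its characters. Lemma \ref{lem:initial} finishes the proof.
\end{proof}

\begin{cor}
If $G$ contains an elementary abelian subgroup of order $2^r$, then $p(G)\geq2^r$. If $G$ contains all sign changes of the coordinates, then $p(G)=2^n$.
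\end{cor}
\begin{proof}
A full representation has dimension at least $2^r$. For $r=n$ use Theorem \ref{thm:exterior}.
\end{proof}

\begin{ex}
Let $G=\{\pm1\}^n$. Each monomial of $\prod_{i}(1+x_i^2)$ is initial for suitable weights, and the resulting characters are distinct. So this polynomial has $\ell_G=2^n$, although it is a sum of two squares. In the same way the form $\prod_{i\geq2}(x_1^2+x_i^2)$ has $\ell_G=2^{n-1}$. Both bounds in Theorem \ref{thm:exterior} are therefore attained.
\end{ex}

\subsection{Sufficient Blocks}

Let $C_W\subset F$ be the set of finite sums of elements $\|\Phi\|^2$ with $\Phi\in M_W$. It is closed under addition and under multiplication by sums of squares of $F$. Tensor products of covariants show that $C_W\cdot C_{W'}\subset C_{W\otimes W'}$. We begin with a dichotomy at a single ordering.

\begin{lemma}\label{lem:dichotomy}
Let $W$ be full, let $S\subset\{1,\dots,n\}$, and let $P$ be an ordering of $F$. Then at least one of the following holds:
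\begin{enumerate}
\item[a)] there is $\Psi\in M_{\Lambda^2V}$ with $\st_P(\|\Psi\|^2)<0$;
\item[b)] there is $\Phi\in M_W$ with $\st_P(\|\Phi\|^2/a_S)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\OO$ be a valuation ring of $L$ over $\OO_P$. Its residue field $\kappa$ is $\R$ or $\C$. Write $\res$ for the residue map, applied coordinatewise to vectors. The stabilizer $H\subset G$ of $\OO$ acts on $\kappa$ by $\R$-automorphisms. We write $g\cdot z$ for the diagonal action on a tensor product such as $L\otimes V$ or $\kappa\otimes V$. The map $\res$ is $H$-equivariant.

Let $b_i\in L$ be a coordinate of $\theta_i$ of least valuation, and put $z_i=\res(\theta_i/b_i)\in\kappa\otimes V$. One coordinate of $z_i$ equals $1$. Since $\theta_i$ is a covariant, $g(b_i)$ is a real linear combination of its coordinates. Therefore
\begin{equation}\label{eq:integral}
g(b_i)/b_i\in\OO\qquad\text{for all }g\in G.
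\end{equation}
For $g\in H$ put $\zeta_i(g)=\res(g(b_i)/b_i)$. From $g\cdot\theta_i=\theta_i$ we obtain
\begin{equation}\label{eq:eigen}
z_i=\zeta_i(g)\,(g\cdot z_i).
\end{equation}
The action of $H$ on $\kappa\otimes V$ preserves Hermitian length, so $|\zeta_i(g)|=1$.

Suppose first that some $z=z_i$ is not real. As one of its coordinates is $1$, the vectors $z$ and $\bar z$ are linearly independent. So $u=z\wedge\bar z$ is nonzero and purely imaginary, and $\langle u,u\rangle<0$. The action of $H$ commutes with conjugation, so $H$ fixes $u$ by \eqref{eq:eigen}. By \eqref{eq:crt} there is $\tilde u\in L\otimes\Lambda^2V$ with residue $u$ at $\OO$ and residue $0$ at all other valuation rings over $\OO_P$. Then $\Psi=\sum_{g\in G}g\cdot\tilde u$ is a covariant. The terms with $g\notin H$ have residue $0$ at $\OO$, so $\res\Psi=|H|\,u$. This gives a).

Suppose now that all $z_i$ are real. They are nonzero and pairwise orthogonal, so they form a basis of $V$. By \eqref{eq:eigen}, each $g\in H$ is diagonal in this basis, with entries $\zeta_i(g)=\pm1$. Hence $H$ is an elementary abelian $2$-group and $\chi=\prod_{i\in S}\zeta_i$ is a character of it. Since $W$ is full, $H$ acts by $\chi$ on some nonzero $\xi\in W$. Let $b=\prod_{i\in S}b_i$. Choose $\varepsilon\in L$ with residue $1$ at $\OO$ and residue $0$ at the other valuation rings over $\OO_P$, and put
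\[
\Phi=\sum_{g\in G}g(\varepsilon)\,g(b)\otimes g\xi\ \in M_W .
\]
By \eqref{eq:integral}, the terms with $g\notin H$ contribute nothing to $\res(\Phi/b)$. Each $g\in H$ contributes $\chi(g)^2\xi=\xi$. Thus $\|\Phi\|^2/b^2$ has residue $|H|^2\|\xi\|^2>0$, while $a_S/b^2$ has residue $\prod_{i\in S}\|z_i\|^2>0$. This gives b).
\end{proof}

The next lemma patches such local statements. The polynomial $c(1-c)^{2k}$ in its proof is borrowed from proofs of Putinar's theorem; see \cite{Schweighofer}.

\begin{lemma}\label{lem:patch}
Let $\mathcal C\subset F$ be closed under addition and under multiplication by sums of squares. If for every ordering $P$ there is $c\in\mathcal C$ with $\st_P(c)<0$, then $-1\in\mathcal C$.
\end{lemma}
\begin{proof}
Scale $c$ so that $\st_P(c)=-1$, and replace it by $c/(1+c^2)\in\mathcal C$. Now $|c|\le1/2$ at all orderings, and $c<-1/4$ near $P$. By compactness there are such elements $c_1,\dots,c_r$ with some $c_j<-1/4$ at each ordering. For large $k$,
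\[
\sum_jc_j(1-c_j)^{2k}\ \le\ \frac r2-\frac14\Big(\frac54\Big)^{2k}\ <\ 0
\]
at every ordering. So $\mathcal C$ contains $-\sigma$ for a nonzero sum of squares $\sigma$. Multiply by $1/\sigma$.
\end{proof}

\begin{prop}\label{prop:sufficient}
If $W$ is full, then every nonnegative invariant polynomial lies in $C_{W\otimes(\R\oplus\Lambda^2V)}$.
\end{prop}
\begin{proof}
By \eqref{eq:pfister} it suffices to show that this set contains each $a_S$. Lemma \ref{lem:dichotomy} shows that
\[
\mathcal C=\{c-c'/a_S \mid c\in C_{\Lambda^2V},\ c'\in C_W\}
\]
satisfies the hypothesis of Lemma \ref{lem:patch}. Hence $(1+c)\,a_S=c'$ for some $c\in C_{\Lambda^2V}$ and $c'\in C_W$. Since $c$ is a sum of squares in $L$, we have $1+c\neq0$. So $a_S=c'(1+c)/(1+c)^2$, as required.
\end{proof}

\subsection{Ranks of the Blocks}

It remains to bound the length of a sum of squares in $F$. We build this field from $\R$ one extension at a time. At each step we approximate continuous functions by norms.

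\begin{prop}\label{prop:step}
Let $F_0\supset\R$ be a real field of transcendence degree $m$, and let $F_1$ be either $F_0(t)$ or a finite extension of $F_0$. If $f\ne0$ is a sum of squares in $F_1$, then
\[
f\beta=\alpha+\sigma,
\]
where $\alpha$ and $\beta$ are sums of $2(m+1)$ squares in $F_1$, and $\sigma$ is a nonzero sum of squares in $F_0$.
\end{prop}
\begin{proof}
Let $\mathcal N$ be the set of elements of $F_0$ of the form $u_1^2+u_2^2-f(u_3^2+u_4^2)$ with $u_i\in F_1$. It is closed under multiplication by Theorem \ref{thm:classical} a). It suffices to find $m+1$ elements of $\mathcal N$ whose sum $-\sigma$ is negative at every ordering of $F_0$.

\medskip\noindent
\emph{Step 1. For each ordering $P$ of $F_0$ there is a monic irreducible $\pi\in F_0[T]$ with the following properties. Its coefficients lie in $[-1,1]$ at every ordering, the real polynomial $\st_P(\pi)$ has a simple real root, and $f$ is a sum of two squares in $F_1[T]/(\pi)$.}

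Let $F_0^h$ be the henselization at $\OO_P$. A finite extension of $F_0^h$ is henselian with residue field $\R$ or $\C$. In the first case it is real, and every sum of squares in it is a square by Hensel's lemma. In the second case it contains $\sqrt{-1}$. So if $F_1/F_0$ is finite, then $f$ is a sum of two squares in each factor of $F_1\otimes_{F_0}F_0^h$.

The same holds for $F_1=F_0(t)$, as in Becker's work \cite{Becker}. Indeed, up to a square in $F_0^h(t)$, the element $f$ is a constant times a product of distinct monic irreducible polynomials. The constant is a sum of squares, hence a square. The root field of each irreducible factor is not real, so it contains $\sqrt{-1}$. That factor is then a product of two conjugate polynomials over $F_0^h(\sqrt{-1})$, so it is a sum of two squares.

In both cases $f$ is a sum of two squares in $F_1\otimes_{F_0}F'$ for a finite extension $F'\subset F_0^h$ of $F_0$. By \eqref{eq:crt}, choose $\tau\in F'$ with residue $1$ at the valuation induced by $F_0^h$ and residue $0$ at the other extensions of $\OO_P$. Since $F'$ lies in the decomposition field, the inclusion is the only $F_0$-embedding of $F'$ into the algebraic closure of $F_0^h$ that induces this valuation \cite[Section 5.2]{EP}. Hence the characteristic polynomial $T^r+\sum_{l\geq1}\gamma_lT^{r-l}$ of $\tau$ lies in $\OO_P[T]$ and reduces to $(T-1)T^{r-1}$. In particular $\tau$ is a simple root, so it generates $F'$. Put $\delta=1/(1+\sum_l\gamma_l^2)$, so that $\st_P(\delta)>0$. The minimal polynomial $\pi=T^r+\sum_l\gamma_l\delta^lT^{r-l}$ of $\delta\tau$ has the required properties.

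\medskip
For such a $\pi$ and any $\phi\in F_0[T]$, the resultant $\Res(\pi,\phi)$ is the norm of $\phi$ from $F_1[T]/(\pi)$ to $F_1$. The form $\langle1,1,-f,-f\rangle$ is isotropic over each factor of this algebra. Theorem \ref{thm:classical} b) gives
\begin{equation}\label{eq:norm}
\Res(\pi,\phi)\in\mathcal N .
\end{equation}
Having a simple real root is an open condition. By compactness, finitely many polynomials $\pi_i$ serve for all orderings. Let $c=(c_1,\dots,c_s)$ be the list of their coefficients, and let
\[
Y=\{\st_P(c)\mid P\text{ an ordering of }F_0\}\subset\R^s .
\]
This set is compact. It lies in the real algebraic set defined by the relations among the $c_l$, which has dimension at most $m$. For $y\in Y$, let $\pi_{i,y}\in\R[T]$ be obtained from $\pi_i$ by replacing $c$ with $y$. Let $\mathcal A$ be the set of uniform limits on $Y$ of real polynomials $\eta(y)$ with $\eta(c)\in\mathcal N$. It is closed under multiplication.

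\medskip\noindent
\emph{Step 2. Each point of $Y$ has an open neighborhood $U\subset Y$ such that $\mathcal A$ contains every continuous function $\psi:Y\to\R$ that equals $1$ outside a compact subset of $U$.}

For suitable $i$ and $U$ we have $\pi_{i,y}=(T-\rho(y))\,q_y(T)$ on $U$, where $\rho$ is continuous and real, and $q_y(\rho(y))\neq0$. Define
\[
\phi_y(T)=1+(\psi(y)-1)\frac{q_y(T)}{q_y(\rho(y))}\quad\text{for }y\in U,\qquad \phi_y(T)=1\quad\text{for }y\notin U.
\]
The coefficients of $\phi_y$ are continuous on $Y$. For $y\in U$, the polynomial $\phi_y$ takes the value $\psi(y)$ at $\rho(y)$ and the value $1$ at all other complex roots of $\pi_{i,y}$. So $\Res(\pi_{i,y},\phi_y)=\psi(y)$ on all of $Y$. Approximate the coefficients of $\phi_y$ uniformly by polynomials in $y$. The resultant becomes a polynomial $\eta(y)$ close to $\psi$, and $\eta(c)\in\mathcal N$ by \eqref{eq:norm}.

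\medskip\noindent
\emph{Step 3. Conclusion.}

The cover from Step 2 has a finite open refinement $\mathcal U_0\cup\dots\cup\mathcal U_m$ in which the members of each $\mathcal U_j$ are pairwise disjoint. To see this, triangulate finely a compact semialgebraic set of dimension at most $m$ that contains $Y$. Let $\mathcal U_j$ consist of the open stars of the barycenters of the $j$-simplices in the barycentric subdivision, intersected with $Y$. Let $(\nu_U)$ be a subordinate partition of unity. By Step 2,
\[
\psi_j=\prod_{U\in\mathcal U_j}\big(1-(m+2)\nu_U\big)=1-(m+2)\sum_{U\in\mathcal U_j}\nu_U
\]
lies in $\mathcal A$, and $\psi_0+\dots+\psi_m=-1$. So there are polynomials $\eta_0,\dots,\eta_m$ with $\eta_j(c)\in\mathcal N$ and $\sum_j\eta_j<0$ on $Y$. Then $\sum_j\eta_j(c)$ is negative at every ordering of $F_0$.
\end{proof}

\begin{cor}\label{cor:pythagoras}
Every sum of squares in $F$ is a sum of $4n(n+1)$ squares in $F$.
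\end{cor}
\begin{proof}
Let $s$ be the least power of two with $s\geq2(n+1)$, so that $s\le4n$. Choose a transcendence basis $t_1,\dots,t_n$ of $F$ and consider the chain
\[
\R(t_1)\subset\R(t_1,t_2)\subset\dots\subset\R(t_1,\dots,t_n)\subset F .
\]
In $\R(t_1)$ every sum of squares is a sum of $2\le s$ squares. Let $F_0\subset F_1$ be a step of the chain, and suppose that $js$ squares suffice in $F_0$. For a nonzero sum of squares $f\in F_1$, write $f\beta=\alpha+\sigma$ as in Proposition \ref{prop:step}. Since $F_1$ is real, $\beta\neq0$. The element $\alpha+\sigma$ is a sum of $j+1$ groups of $s$ squares. By Theorem \ref{thm:classical} a), each group remains a sum of $s$ squares after division by $\beta$. So $(j+1)s$ squares suffice in $F_1$. After $n$ steps we reach $(n+1)s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} b)]
Let $W'=W\otimes(\R\oplus\Lambda^2V)$, and let $(\Phi_j)$ be an orthogonal basis of $M_{W'}$. By Proposition \ref{prop:sufficient} we have $f=\sum_j\sigma_j\|\Phi_j\|^2$, where the $\sigma_j$ are sums of squares in $F$. Write $\sigma_j=\sum_{l=1}^{4n(n+1)}c_{jl}^2$ by Corollary \ref{cor:pythagoras}. Then $f=\sum_l\big\|\sum_jc_{jl}\Phi_j\big\|^2$.
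\end{proof}

\section{Application to Symmetric Polynomials}\label{sec:symmetric}

We now take $G=S_n$ and put $k=\lfloor n/4\rfloor$. For a partition $\lambda$ of $n$ with conjugate $\lambda'$, let $r(\lambda)=\max(\lambda_1,\lambda_1')$. We use standard facts on representations of $S_n$ from \cite[Chapter 7]{Stanley}. The extremal example is the subdiscriminant
\[
\Delta=\sum_{|I|=n-k}\ \prod_{\substack{i,j\in I\\ i<j}}(x_i-x_j)^2 .
\]

\begin{theorem}\label{thm:symmetric}
Every nonnegative symmetric polynomial has a certificate of rank at most $8n^4\binom nk$ in which all nonzero blocks $Q_\lambda$ satisfy $r(\lambda)\geq n-k-2$. Every certificate for $\Delta$ has a nonzero block with $r(\lambda)\le n-k$. For large $n$,
\[
\frac1e\binom nk\le\ell_{S_n}(\Delta)\le\binom nk .
\]
In particular $p(S_n)=(4/3^{3/4})^{n+o(n)}$.
\end{theorem}

The proof uses two lemmas. Let $W_j$ be the permutation representation on subsets of size $j$. For $j\le n/2$ it is the sum of the irreducibles $[n-i,i]$ with $0\le i\le j$.

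\begin{lemma}\label{lem:full}
The representation $W=W_k\oplus(\sgn\otimes W_k)$ is full.
\end{lemma}
\begin{proof}
Let $E\subset S_n$ be an elementary abelian $2$-subgroup and $\chi$ a character of $E$. On each orbit $O\subset\{1,\dots,n\}$, the group $E$ acts through a quotient $E_O$ that acts regularly. Since $E$ embeds in $\prod_OE_O$, we can write $\chi=\prod_O\chi_O$ with $\chi_O$ a character of $E_O$.

If $|O|\geq4$, then $E_O$ consists of even permutations. So the restriction of $\sgn$ to $E$ is the product of the nontrivial characters of the groups $E_O$ with $|O|=2$. As $W\cong\sgn\otimes W$, we may multiply $\chi$ by $\sgn$. We may thus assume that $\chi_O\neq1$ for at most half of the orbits of size two.

Form a set $J$ by choosing one point in each orbit with $\chi_O\neq1$. Then $|J|\le k$. An element of $E$ that preserves $J$ fixes each point of $J$. It therefore acts trivially on these orbits and lies in $\ker\chi$. By Frobenius reciprocity $\chi$ occurs in $W_{|J|}$, and hence in $W_k$.
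\end{proof}

\begin{lemma}\label{lem:dimension}
For large $n$, every $\lambda$ with $r(\lambda)\le n-k$ satisfies $\dim[\lambda]\geq e^{-1}\binom nk$.
\end{lemma}
\begin{proof}
We may assume $r=r(\lambda)=\lambda_1$. Put $\mu_j=\lambda_j'-1$, so that $\mu_1+\dots+\mu_r=n-r$. The product of the hook lengths below the first row is at most $(n-r)!$. The hook length formula therefore gives
\[
\dim[\lambda]\ \geq\ \binom nr\prod_{j=1}^r\Big(1+\frac{\mu_j}{r-j+1}\Big)^{-1}\ \geq\ \binom nr e^{-\tau},
\qquad\text{where}\quad \tau=\sum_{j=1}^r\frac{\mu_j}{r-j+1}.
\]
Suppose $r\geq2n/3$. If $\mu_j\neq0$, then $j\le n-r$, and so $r-j+1>n-r$. Hence $\tau\le1$. Also $\binom nr\geq\binom nk$, which proves the claim in this case.

Suppose $n/3\le r<2n/3$. The $\mu_j$ are nonincreasing, so Chebyshev's sum inequality gives $\tau\le\frac{n-r}{r}(1+\log r)\le2(1+\log n)$. Here $\binom nr\geq\binom n{\lceil n/3\rceil}$, which exceeds $\binom nk$ by an exponential factor.

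Finally, suppose $r<n/3$. Let $s\le\sqrt n$ be the side of the Durfee square. A row or column of length $l$ satisfies $l^2\le r\max(l-s,0)+sl$. The numbers $\max(l-s,0)$, taken over all rows and columns, add up to $n-s^2$. So the sum of all hook lengths is
\[
\tfrac12\Big(\sum_i\lambda_i^2+\sum_j(\lambda_j')^2\Big)\le\frac{rn}2+sn .
\]
By the inequality of arithmetic and geometric means, $\dim[\lambda]\geq(n/e)^n/(n/6+\sqrt n)^n$. This exceeds $2^n$ for large $n$, because $6/e>2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:symmetric}]
Apply Theorem \ref{thm:main} b) to the representation $W$ of Lemma \ref{lem:full}. It has dimension $2\binom nk$, and its constituents satisfy $r(\lambda)\geq n-k$. Tensoring with $V$ moves at most one box of a partition, and $\Lambda^2V\subset V\otimes V$. This proves the first assertion.

Let $m=\lfloor n/2\rfloor\geq2k$, and let $E$ be generated by the transpositions $(2i-1\ \,2i)$ for $i\le m$. Use the coordinates $t_i=x_{2i-1}-x_{2i}$ and $u_i=x_{2i-1}+x_{2i}$, together with $u_{m+1}=x_n$ if $n$ is odd. A set $I$ of size $n-k$ contains at least $m-k$ of the pairs $\{2i-1,2i\}$, and equality occurs. So the part of $\Delta$ of lowest degree in $t$ has the form
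\[
\sum_{|S|=m-k}c_S(u)\prod_{i\in S}t_i^2 ,
\]
where the $c_S$ are nonzero sums of squares. Give the $t_i$ weights close to $1$ and the $u_i$ weights close to $0$. Then $\chi_\Delta$ is $-1$ on $m-k\geq k$ of the transpositions and $+1$ on the other $k$.

By Lemmas \ref{lem:dictionary} and \ref{lem:initial}, every certificate for $\Delta$ has a nonzero block $Q_\lambda$ such that $[\lambda]$ contains $\chi_\Delta$. In particular, $k$ disjoint transpositions act by $-1$ on a common nonzero vector of $[\lambda]$. By Pieri's rule, $\lambda$ is obtained from a partition of $n-2k$ by adding $k$ vertical strips of size two. So $\lambda_1\le n-k$. The transpositions acting by $+1$ give $\lambda_1'\le n-k$ in the same way. Lemma \ref{lem:dimension} now bounds $\ell_{S_n}(\Delta)$ from below.

The definition of $\Delta$ is a certificate with $\binom nk$ squares, since $S_n$ permutes the products $\prod_{i<j}(x_i-x_j)$ over the sets $I$ up to sign. The growth rate follows from Stirling's formula.
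\end{proof}

\begin{ex}
Without symmetry, $\Delta$ has a short certificate. By the Cauchy--Binet formula it is the Gram determinant of the vectors $(x_1^j,\dots,x_n^j)$ for $0\le j<n-k$. Gram--Schmidt over $L$ writes it as a product of sums of $n$ squares. By Theorem \ref{thm:classical} a), it is a sum of $2^{\lceil\log_2n\rceil}<2n$ squares of rational functions. Requiring the Gram matrix to be invariant raises this number to $(4/3^{3/4})^{n+o(n)}$, and no denominator improves on the defining formula of $\Delta$ by more than a factor $e$ once $n$ is large.
\end{ex}

\end{document}
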